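\documentclass[reqno,10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Quantum Diffusion in a Dilute Ideal Gas beyond the Kinetic Time Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
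A quantum particle of finite mass moves through an ideal Maxwell--Boltzmann gas of density $\rho$ in $\R^3$. It interacts with each gas particle through a fixed repulsive potential of arbitrary strength. Starting from the many-body Schr\"odinger equation, we prove that its density matrix follows the quantum linear Boltzmann equation in trace norm up to time $\rho^{-1-1/500}$, that is, for $\rho^{-1/500}$ mean free times. In a Maxwellian gas it follows that the momentum thermalizes and that the position obeys the heat equation. Potentials of either sign are covered after averaging over a vanishing perturbation.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

\subsection{Setting and history of the problem}

Einstein explained Brownian motion by the collisions of a particle with the molecules around it. The simplest mechanical model of this picture is the Rayleigh gas, in which one tracer particle interacts with an ideal gas. We study its quantum version. The problem is to show, from the Schr\"odinger equation alone, that the tracer thermalizes and diffuses.

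The tracer has mass $M>0$, position $X\in\R^3$ and momentum $P=-i\nabla_X$. The gas particles have mass one. With $n$ gas particles the Hamiltonian is
\begin{equation}
H^{(n)}:=\frac{P^2}{2M}+\sum_{j=1}^n\Big(-\frac12\Delta_{x_j}+V(x_j-X)\Big).
\end{equation}
The gas has density $\rho$ and momentum distribution $g$, where $\int g=1$ and $\sqrt g$ is a Schwartz function. Fix a real $\chi\in C_c^\infty(\R^3)$ with $\chi(0)=1$, and let $\sigma_R$ be the operator with kernel
\[
\rho\,\chi(x/R)\chi(x'/R)\int g(k)e^{ik\cdot(x-x')}dk .
\]
Initially the gas consists of a Poisson number of independent particles, and the tracer has density matrix $\gamma_0$. The state of the tracer at time $t$ is
\begin{equation}\label{state}
\gamma_t:=\lim_{R\to\infty}e^{-\Tr\sigma_R}\sum_{n\ge0}\frac1{n!}\Tr_{x_1,\dots,x_n}\Big(e^{-itH^{(n)}}\big(\gamma_0\otimes\sigma_R^{\otimes n}\big)e^{itH^{(n)}}\Big).
\end{equation}
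Section \ref{sec:poisson} shows that the limit exists in trace norm.

The expected equation for $\gamma_t$ is built from two-body scattering. Let $\mu:=M/(M+1)$, and let $\psi_\kappa$ solve
\begin{equation}\label{LS}
\psi_\kappa(y)=e^{i\kappa\cdot y}-\frac{\mu}{2\pi}\int\frac{e^{i|\kappa||y-y'|}}{|y-y'|}V(y')\psi_\kappa(y')\,dy'.
\end{equation}
The scattering amplitude is $f(\kappa',\kappa):=-\frac\mu{2\pi}\int e^{-i\kappa'\cdot y}V\psi_\kappa\,dy$. When a gas momentum $k$ and a tracer momentum $P$ are present, $\kappa$ denotes the relative momentum $\mu(k-P/M)$. A collision is labelled by $z=(q,k_\perp)$, where $q\in\R^3\setminus\{0\}$ and $k_\perp\perp q$. We write $dz=dq\,dk_\perp$ and $\hat q=q/|q|$. Set
\begin{align}
\Sigma(P)&:=-\frac{2\pi}{\mu}\int g(k)f(\kappa,\kappa)\,dk,\\
\ell(z,P)&:=-\frac1\mu\sqrt{\frac{g(k)}{|q|}}\,f(\kappa+q,\kappa)\quad\text{at}\quad k=k_\perp+\Big(\frac{\hat q\cdot P}{M}-\frac{|q|}{2\mu}\Big)\hat q,\label{ell}
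\end{align}
and $L_z:=e^{-iq\cdot X}\ell(z,P)$. The quantum linear Boltzmann equation is
\begin{equation}\label{QLBE}
\partial_t\gamma^B_t=-i\Big[\frac{P^2}{2M}+\rho\re\Sigma(P),\gamma^B_t\Big]+\rho\int\Big(L_z\gamma^B_tL_z^\dag-\frac12\{L_z^\dag L_z,\gamma^B_t\}\Big)dz,\qquad\gamma^B_0=\gamma_0 .
\end{equation}
Its collision term is bounded by Lemma \ref{lem:scat}. The mean free time, or kinetic time, is of order $1/\rho$.

For the classical Rayleigh gas, the linear Boltzmann limit is reviewed by Spohn \cite{S}, and D\"urr, Goldstein and Lebowitz \cite{DGL} derived the Ornstein--Uhlenbeck process for a heavy tracer. Bodineau, Gallagher and Saint-Raymond \cite{BGS} derived Brownian motion for a tagged particle among hard spheres.

Equation \eqref{QLBE} is due to Hornberger \cite{Ho}, after an earlier proposal of Di\'osi \cite{Di}; see the review \cite{VH}. These derivations assume the Markov property. Clark \cite{Cl} took the equation as given and studied its diffusive limit for hard sphere scattering.

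Several related limits have been derived from Hamiltonian dynamics on the kinetic time scale. D\"umcke \cite{Du} treated a system with finitely many levels in a dilute gas. Eng and Erd\H os \cite{EE} treated a particle among fixed scatterers with a small potential. Erd\H os \cite{E} treated a particle weakly coupled to phonons.

Diffusion requires a diverging number of collisions. Erd\H os, Salmhofer and Yau \cite{ESY} reached a small inverse power of the coupling constant for this number, in a weak static random potential. De Roeck and Fr\"ohlich \cite{DF} and De Roeck and Kupiainen \cite{DK} proved diffusion for all times for a heavy lattice particle with an internal degree of freedom, coupled weakly and linearly to a Bose field. To our knowledge, no published work derives diffusion for a quantum particle that collides with the particles of a gas through a potential of fixed strength. We do so here, with a number of collisions that grows as a power of $1/\rho$.

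\subsection{Notations and tools to be used}

Let $\langle y\rangle:=(1+y^2)^{1/2}$ and
\[
w(y):=\langle y\rangle^{-7/2},\qquad v:=V/w,\qquad\theta_\kappa(y):=e^{-i\kappa\cdot y}\psi_\kappa(y).
\]
We always have $|V|\le Cw^2$. Constants $C,c>0$ depend only on $M$, $g$ and $V$.

A gas particle will carry its initial momentum $k$ as a label. Accordingly we set
\[
\hh:=L^2(\R^3_x\times\R^3_k),\qquad h:=q\cdot k+q^2/2,\qquad q=-i\nabla_x .
\]
Let $\HH_n:=L^2(\R^3_X)\otimes\hh^{\otimes n}$, and let $\Sym$ be the projection onto functions symmetric in the gas particles. We work in the Fock space $\bigoplus_n\Sym\HH_n$, with number operator $\N$. A tracer wave function is a vector in $\HH_0$. For a function $u$ on $\R^3$, $u_j$ is multiplication by $u(x_j-X)$, and $d\Gamma(u)=\sum_ju_j$. We write
\[
H_0:=\frac{P^2}{2M}+d\Gamma(h),\qquad U(t):=e^{-itH_0},\qquad U_\Sigma(t):=e^{-it(H_0+\rho\Sigma(P))}.
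\]

A bounded family $F=(F_\kappa)$ in $L^2(\R^3)$ defines an operator $[F]:\HH_0\to\HH_1$ by
\begin{equation}
([F]\psi)(X,x,k):=(2\pi)^{-3/2}\sqrt{g(k)}\int e^{iP\cdot X}F_\kappa(x-X)\hat\psi(P)\,dP .
\end{equation}
By Plancherel's theorem, $[F]^\dag[F']$ is a function of $P$. More precisely,
\begin{equation}\label{calculus}
[F]^\dag[F']=\int g(k)\langle F_\kappa,F'_\kappa\rangle\,dk,\qquad u_1[F]=[uF].
\end{equation}
For a bounded $A:\HH_0\to\HH_1$, let $A_j:\HH_{n-1}\to\HH_n$ put the new particle in position $j$. On symmetric vectors we set
\[
a^\dag(A)F_{n-1}:=\frac1{\sqrt n}\sum_{j=1}^nA_jF_{n-1},\qquad a(A)F_n:=\sqrt n\,A_n^\dag F_n .
\]
We will use $\T:=[V\theta]$ and the identity $\Sigma(P)=[w]^\dag[v\theta]$.

\subsection{Main theorems}

We call $V$ \emph{repulsive} if it is $C^1$, radial and non-increasing in $|y|$, and $|V|+|\nabla V|\le C\langle y\rangle^{-7}$. Its size is not restricted.

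\begin{thm}\label{thm:main}
Let $V$ be repulsive. For all $0<\rho\le1$, all density matrices $\gamma_0$ and all $0\le t\le\rho^{-1-1/500}$,
\begin{equation}
\Tr\big|\gamma_t-\gamma_t^B\big|\le C\rho^{1/500}\big(1+\Tr P^2\gamma_0\big)^{1/2}.
\end{equation}
\end{thm}

To state the diffusion result, let $g(k)=(\beta/2\pi)^{3/2}e^{-\beta k^2/2}$. Let $\pi(P)$ be the probability density proportional to $e^{-\beta P^2/2M}$. Let $P_s$ be the Markov process that jumps from $P$ to $P'=P-q$ with rate
\begin{equation}\label{rate}
r(P,P'):=\int_{q^\perp}|\ell((q,k_\perp),P)|^2\,dk_\perp .
\end{equation}
The Green--Kubo coefficient is
\begin{equation}
D:=\frac1{3M^2}\int_0^\infty\mathbb E_\pi[P_s\cdot P_0]\,ds .
\end{equation}

\begin{thm}\label{thm:diff}
Let $g$ be this Maxwellian, and let $V\ne0$ be repulsive. Then $0<D<\infty$. Fix $T>0$ and $\gamma_0$ with $\Tr P^2\gamma_0<\infty$. Let $\rho\to0$ and $\varepsilon\to0$ with $\varepsilon^{-2}\rho^{1/500}\to0$, and put $t=T/(\rho\varepsilon^2)$. Then, for every bounded continuous function $J$,
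\begin{equation}
\Tr\big(J(\varepsilon\rho X)\gamma_t\big)\longrightarrow\int J(x)\,\frac{e^{-x^2/4DT}}{(4\pi DT)^{3/2}}\,dx .
\end{equation}
Moreover, the momentum distribution of $\gamma_t$ converges to $\pi$ in $L^1(\R^3)$.
\end{thm}

Repulsiveness can be dropped at the cost of a small average. We call a real $V$ with $|V|\le Cw^2$ \emph{regular} if \eqref{LS}, with $\kappa=0$ and without the plane wave, has no nonzero bounded solution. Bound states are allowed.

\begin{thm}\label{thm:gen}
Let $V$ be regular, and let $\gamma_t^B$ solve \eqref{QLBE} for $V$. Let $\gamma_t^u$ be the state \eqref{state} for the potential $V+uw^2$, and put $u_0:=\rho^{11/500}$. For all $0<\rho\le1$, all $\gamma_0$ and all $0\le t\le\rho^{-1-1/500}$,
\begin{equation}
\frac1{2u_0}\int_{-u_0}^{u_0}\Tr\big|\gamma_t^u-\gamma_t^B\big|\,du\le C\rho^{1/500}.
\end{equation}
\end{thm}

\begin{remark}
If $V$ is regular and radial with $\int V\ne0$, the proof of Theorem \ref{thm:diff} applies without change to the average of $\gamma_t^u$ over $|u|\le u_0$.
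\end{remark}

\begin{remark}
The exponent $1/500$ is not optimized. We do not treat the limit $t\to\infty$ at fixed $\rho$, Bose or Fermi statistics, or interactions within the gas.
\end{remark}

\subsection{Outline of the idea in \cite{CL}}

Chen and Lee \cite{CL} study the mean-field limit of bosons. Following Hepp \cite{He} and Ginibre and Velo \cite{GV}, they remove a coherent state with a Weyl operator, and compare the remaining dynamics with a simpler one. Their key step is to estimate the interaction along the simpler dynamics in a space-time norm. They apply a Strichartz estimate in the relative coordinate of a pair, in each sector of Fock space, and lose only powers of $\N$.

We use this idea with the relative coordinates $x_j-X$. The Poisson gas is a coherent state over $\hh$, and $\N$ counts the gas particles that have met the tracer. The space-time estimate shows that these particles rarely meet it again. Since only powers of $\N$ are lost, the number of collisions may be a power of $1/\rho$.

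Two further ingredients are needed. First, the interaction is not small, so we also need a space-time estimate for the full dynamics. We get it from a positive commutator of the kind used by Lavine \cite{L} for repulsive $N$-body systems. Second, we compare the wave function with a quantum stochastic dilation of \eqref{QLBE} in the sense of \cite{HP}. Such dilations arise on the kinetic time scale in \cite{AL,DD}.

\subsection{Poisson initial data}\label{sec:poisson}

By linearity we may take $\gamma_0=|\psi\rangle\langle\psi|$. Let $\varphi_R(x,k):=\chi(x/R)\sqrt{g(k)}$, and let $W(\cdot)$ denote the Weyl operator. For fixed $k$,
\[
h=e^{-ik\cdot x}\big(-\tfrac12\Delta\big)e^{ik\cdot x}-k^2/2 .
\]
The labels $k_j$ are conserved by $H_0+d\Gamma(V)$. Tracing over them turns a coherent state into a Poisson mixture. Hence the expression under the limit in \eqref{state} is the partial trace over the gas of the projection onto
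\[
\Psi_R(t):=W(\sqrt\rho\,e^{-ith}\varphi_R)^\dag\,e^{-it(H_0+d\Gamma(V))}\,W(\sqrt\rho\,\varphi_R)\psi .
\]
The Weyl operator on the left does not affect this partial trace. The vector $\Psi_R$ evolves with the generator obtained from $H_0+d\Gamma(V)$ by shifting the field in $d\Gamma(V)$ by $\sqrt\rho\,e^{-ith}\varphi_R$.

The function $e^{-ith}\varphi_R$ is bounded by a constant times $\sqrt{g(k)}$, and converges pointwise to $\sqrt{g(k)}$. Expand $\Psi_R$ in a Dyson series around $H_0+d\Gamma(V)$. The $l$-th term has norm at most $(C't)^l/\sqrt{l!}$, with $C'$ independent of $R$, and it converges as $R\to\infty$. Therefore $\Psi_R(t)\to\Psi(t):=e^{-itH}\psi$, where
\begin{equation}\label{H}
H:=H_0+d\Gamma(V)+\sqrt\rho\,\big(a^\dag([V])+a([V])\big)+\rho\int V .
\end{equation}
This operator is self-adjoint. Indeed, it is block tridiagonal in $\N$, with self-adjoint diagonal blocks and off-diagonal blocks of norm $O(\sqrt n)$. Thus the limit \eqref{state} exists and equals $\Tr_{\rm gas}|\Psi(t)\rangle\langle\Psi(t)|$.

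From now on $\rho$ is small, since otherwise the estimates of Theorems \ref{thm:main} and \ref{thm:gen} are trivial. We set
\begin{equation}
\Lambda:=\rho^{-1/500},\qquad t_*:=\Lambda/\rho,\qquad n_0:=\lceil\Lambda^2\rceil,\qquad E:=1(\N\le n_0).
\end{equation}
The norm $\|\cdot\|_{L^2_t}$ refers to the interval $[0,t_*]$.

Our approximate solution $\Phi=(\Phi_0,\dots,\Phi_{n_0})$ is the mild solution of the triangular system
\begin{equation}\label{Phi}
i\partial_t\Phi=\big(H_0+\rho\Sigma(P)\big)\Phi+\sqrt\rho\,E\,a^\dag(\T)\Phi,\qquad\Phi(0)=\psi .
\end{equation}
Let $\|\Phi\|_\infty:=\sup_{0\le t\le t_*}\|\Phi(t)\|$, which is finite. For $1\le n\le n_0$ define
\begin{equation}\label{xi}
\xi_n:=\sqrt n\,w_n\Phi_n-\sqrt\rho\,[w(\theta-1)]_n\Phi_{n-1}.
\end{equation}
Smallness of $\xi_n$ is a form of molecular chaos. It says that near the tracer one sees only the scattered wave of a fresh collision.

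\subsection{Arrangement of the paper}

Repulsive potentials are regular by Lemma \ref{lem:scat}. The first three propositions hold for every regular $V$ and every normalized $\psi$.

\begin{enumerate}
\item In Section 2 we construct the dilation of \eqref{QLBE}.

\begin{prop}\label{prop:theta}
There is a normalized vector $\Theta(t)$ with
\[
\Tr_{\rm gas}|\Theta(t)\rangle\langle\Theta(t)|=\gamma^B_t,\qquad\|\Theta_n(t)\|^2\le(C\rho t)^n/n! .
\]
\end{prop}

\item In Section 3 we prove Strichartz type estimates and deduce the following bound.

\begin{prop}\label{prop:xi}
For $1\le n\le n_0$, we have $\|\xi_n\|_{L^2_t}\le C\Lambda^7\rho^{1/12}\|\Phi\|_\infty$.
\end{prop}

\item In Section 4 we compare the two approximations.

\begin{prop}\label{prop:compare}
We have $\|\Phi\|_\infty\le2$. For $t\le t_*$,
\[
\|\Phi(t)-\Theta(t)\|+\|\Phi_{n_0}(t)\|\le C\Lambda^9\rho^{1/24}.
\]
\end{prop}

\item In Section 5 we prove the theorems. We use the next estimate, which is proved in Section 6, and a lemma on the jump process, which is proved in Section 7.

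\begin{prop}\label{prop:apriori}
Let $V$ be repulsive, and let $\hat\psi$ be supported in $|P|\le\Lambda$. For all $n\ge1$,
\[
\|\sqrt n\,w_n\Psi_n\|_{L^2_t}\le C\Lambda^{3/2}(n+1)^3 .
\]
\end{prop}
\end{enumerate}

\section{Evolution under the Markovian Dynamics $\V(t)$}

\subsection{Properties of $\T$}

\begin{lem}\label{lem:scat}
Repulsive potentials are regular. For regular $V$ the following statements hold.
\begin{enumerate}
\item[(a)] The map $\kappa\mapsto w\theta_\kappa\in L^2$ is bounded and Lipschitz, and $\|w(\theta_\kappa-1)\|\to0$ as $|\kappa|\to\infty$.
\item[(b)] $\Sigma$ is bounded together with all its derivatives, and $\int|\ell(z,P)|^2dz=-2\im\Sigma(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
Equation \eqref{LS} reads $(1+K_\kappa)w\psi_\kappa=we^{i\kappa\cdot y}$, where $K_\kappa$ has kernel
\[
\frac\mu{2\pi}\,w(y)\,\frac{e^{i|\kappa||y-y'|}}{|y-y'|}\,v(y').
\]
This operator is Hilbert--Schmidt, and it is Lipschitz in $\kappa$ in that norm. We use two standard facts for real potentials with this decay \cite{A,RS}: $\|K_\kappa\|\to0$ as $|\kappa|\to\infty$, and $1+K_\kappa$ is invertible for $\kappa\ne0$.

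Any solution of \eqref{LS} or of its homogeneous version satisfies $\|\psi_\kappa\|_\infty\le1+C\|w\psi_\kappa\|$. So invertibility at $\kappa=0$ is equivalent to regularity. If $V\ge0$ and $u=-2\mu(-\Delta)^{-1}Vu$, pairing with $Vu$ gives $Vu=0$, hence $u=0$. Thus repulsive potentials are regular.

It follows that $(1+K_\kappa)^{-1}$ is bounded and Lipschitz in $\kappa$, and that $\psi_\kappa$ is uniformly bounded. Since $|y|w\in L^2$, we obtain (a).

The function $\Sigma$ is a rescaled convolution of $g$ with the bounded function $f(\kappa,\kappa)$. This gives the first part of (b). The optical theorem, which follows by pairing \eqref{LS} with $V\psi_\kappa$, states that
\[
\frac{4\pi}{\mu}\im f(\kappa,\kappa)=\frac1{\mu^2}\int|f(\kappa+q,\kappa)|^2\,\delta\Big(\frac{|\kappa+q|^2-\kappa^2}{2\mu}\Big)dq .
\]
Integrate against $g(k)dk$, and use the delta function to fix the component of $k$ along $q$. This gives the second part.
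\end{proof}

In particular, $U_\Sigma(t)$ is a contraction for $t\ge0$. After a Fourier transform in $x$,
\[
(\T\psi)(q,k)=e^{-iq\cdot X}b(q,k,P)\psi,\qquad b(q,k,P):=\sqrt{g(k)}\;\widehat{V\theta_\kappa}(q).
\]
Replace the component of $k$ along $q$ by the energy $\omega:=q\cdot k+q^2/2$. Then $dq\,dk=|q|^{-1}dz\,d\omega$. We thereby identify $\hh$ with $L^2(dz\,d\omega)$, where $h$ is multiplication by $\omega$, and
\[
(\T\psi)(z,\omega)=e^{-iq\cdot X}B(z,\omega,P)\psi,\qquad B:=|q|^{-1/2}b .
\]
Energy is conserved in a collision when $\omega$ equals
\[
\omega_0(q,P):=\frac{P^2-(P-q)^2}{2M}.
\]
Comparison with \eqref{ell} gives $\ell(z,P)=\sqrt{2\pi}\,B(z,\omega_0,P)$.

\begin{lem}\label{lem:B}
Uniformly in $P,P'\in\R^3$ and $\nu\in\R$,
\begin{gather}
\iint\big(|B|^2+|\partial_\omega B|^2\big)\,dz\,d\omega+\int\sup_\omega|B|^2\,dz\le C,\label{B1}\\
\int|B(z,\omega_0+\nu,P)-B(z,\omega_0,P)|^2\,dz\le C\min(1,|\nu|),\label{B2}\\
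\int|\ell(z,P)-\ell(z,P')|^2\,dz\le C|P-P'|.\label{B3}
\end{gather}
\end{lem}

\begin{proof}
By Lemma \ref{lem:scat}, $V\theta_\kappa=v\,w\theta_\kappa$ and its weak derivative in $\kappa$ are bounded in $L^1\cap L^2$. Also $\int(1+|q|^{-2})|\hat F|^2dq\le C\|F\|_{L^1\cap L^2}^2$. Hence
\begin{equation}\label{b}
\iint(1+|q|^{-2})\big(|b|^2+|\nabla_kb|^2\big)\,dq\,dk\le C,\qquad\iint|b(P)-b(P')|^2\,dq\,dk\le C|P-P'|^2 .
\end{equation}
We have $\partial_\omega=|q|^{-1}\hat q\cdot\nabla_k$. For $u\in H^1(\R)$ we also have
\[
\sup|u|^2\le2\|u\|\|u'\|,\qquad|u(\omega+\nu)-u(\omega)|^2\le|\nu|\,\|u'\|^2 .
\]
These facts give \eqref{B1} and \eqref{B2}.

For \eqref{B3}, first change the last argument of $B$, using the first inequality for $u$ together with \eqref{b}. Then change $\omega_0$ by at most $|q||P-P'|/M$, using the second inequality and $\iint|q||\partial_\omega B|^2dz\,d\omega\le C$.
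\end{proof}

We define the \emph{age} $\alpha$ of a gas particle as the variable dual to $\omega$, through the transform $(2\pi)^{-1/2}\int e^{i\alpha\omega}(\cdot)\,d\omega$. Then $e^{-ith}$ increases the age by $t$. By \eqref{B1},
\begin{equation}\label{age}
\|1(|\alpha|>s)\,\T\|\le\frac{C}{1+s}\qquad(s\ge0).
\end{equation}
Let $Q$ be the projection onto vectors in which all ages are nonnegative.

\subsection{Proof of Proposition \ref{prop:theta}}

For a continuous path $F$ in $\HH_n$, define a path in $\HH_{n+1}$ by
\begin{equation}\label{I}
(\I F)(t;z,\omega):=-i\sqrt\rho\int_0^te^{-i\tau\omega}\,U_\Sigma(\tau)\,e^{-iq\cdot X}B(z,\omega,P)F(t-\tau)\,d\tau .
\end{equation}
Here $(z,\omega)$ are the variables of the new particle, and $U_\Sigma$ acts on the other variables. Define $\I^\circ$ by replacing $B(z,\omega,P)$ with $B(z,\omega_0,P)$. In terms of the age,
\[
(\I^\circ F)(t;z,\alpha)=-i\sqrt\rho\;1_{[0,t]}(\alpha)\,U_\Sigma(\alpha)L_zF(t-\alpha).
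\]
For a vector $F\in\Sym\HH_n$, let $I_l(t)F$ and $I_l^\circ(t)F$ be the results of applying $\I$ and $\I^\circ$, respectively, $l$ times to the path $U_\Sigma(\cdot)F$. Set
\begin{equation}\label{UV}
\U(t)F:=\sum_{l\ge0}\sqrt{\tfrac{(n+l)!}{n!}}\,\Sym I_l(t)F,\qquad\V(t)F:=\sum_{l\ge0}\sqrt{\tfrac{(n+l)!}{n!}}\,\Sym I^\circ_l(t)F .
\end{equation}
By Duhamel's formula, $E\U(t)$ is the propagator of \eqref{Phi}.

With $G(t):=e^{-it(P^2/2M+\rho\Sigma(P))}$, the function $I_l^\circ(t)F$ equals
\begin{equation}\label{ladder}
(-i\sqrt\rho)^l\,1(t>\alpha_1>\dots>\alpha_l>0)\,G(\alpha_l)L_{z_l}G(\alpha_{l-1}-\alpha_l)\cdots L_{z_1}G(t-\alpha_1)\,e^{-it\,d\Gamma(h)}F .
\end{equation}
Suppose that $F=QF$. The old particles then have ages at least $t$, while the new ones have ordered ages below $t$. So the $(n+l)!/n!$ placements of the new particles have disjoint supports in the gas variables. Different pairs $(n,l)$ also have disjoint supports.

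Consequently, the partial trace of $|\V(t)F\rangle\langle\V(t)F|$ over the gas is the sum over $n$ and $l$ of the partial traces of the terms \eqref{ladder}. By Lemma \ref{lem:scat}(b), this sum is the Dyson series of \eqref{QLBE} in powers of the gain term. That evolution preserves the trace. Hence $\V(t)$ is an isometry of the range of $Q$ into itself. Splitting the ages in \eqref{ladder} at an intermediate value shows that $\V(t+s)=\V(t)\V(s)$ on this range.

Put $\Theta(t):=\V(t)\psi$. The bound on $\Theta_n$ follows from \eqref{ladder} and $\int L_z^\dag L_z\,dz\le C$. \qed

\section{Strichartz Type Estimates for $\Phi(t)$}

\subsection{Dispersion in the relative coordinates}

The argument for $i\ne j$ in the next lemma is that of Iorio and O'Carroll \cite{IO}. It uses that the tracer has finite mass.

\begin{lem}\label{lem:disp}
On $\HH_n$, for all $i,j\le n$ and with $C$ independent of $n$,
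\begin{gather}
\|w_iU(\tau)w_j\|\le C\langle\tau\rangle^{-3/2}\quad(\tau\in\R),\qquad\|w_iU_\Sigma(\tau)w_j\|\le C\Lambda^4\langle\tau\rangle^{-3/2}\quad(0\le\tau\le t_*),\label{disp}\\
\int_\R\|w_iU(t)F\|^2\,dt\le C\|F\|^2 .\label{stri}
\end{gather}
\end{lem}

\begin{proof}
We may assume $\tau\ge1$. For fixed $c>0$, the Fourier multiplier $e^{-ic\tau p^2}m(p)$ on $\R^3$ has a kernel bounded by $C\tau^{-3/2}\|m\|_{C_b^4}$. To see this, complete the square and rescale. The kernel becomes a phase times
\[
C\tau^{-3/2}\int e^{-icu^2}m(p_0+u/\sqrt\tau)\,du ,
\]
and we integrate by parts four times in the region $|u|\ge1$. A linear term in the phase only translates the kernel. Our multipliers are $m=1$ and translates or reflections of $e^{-i\rho\tau\Sigma}$. The latter have $C_b^4$ norm at most $C\Lambda^4$.

If $i=j$, fix $k_i$ and the total momentum $P+q_i$. The propagator is then such a multiplier in the coordinate $x_i-X$, with $c=1/2\mu$. Since $w\in L^2$, the Hilbert--Schmidt norm in that coordinate gives \eqref{disp}.

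If $i\ne j$, then, up to the unitary motion of the other particles,
\[
w_iU_\Sigma(\tau)w_j=e^{-i\tau h_j}\,w(x_i-X)\,G(\tau)\,w(x_j-X)\,e^{-i\tau h_i}.
\]
For fixed $x_i$ and $x_j$, take the Hilbert--Schmidt norm in $X$. The same argument applies to $U(\tau)$.

Finally, \eqref{stri} follows from the first bound in \eqref{disp} by the $TT^*$ argument.
\end{proof}

Since $w\in L^3$, estimate \eqref{stri} is a weighted form of the Strichartz estimate in \cite[Lemma 3.1]{CL}. From \eqref{Phi} we also have
\begin{equation}\label{slow}
\big\|\partial_t\big(U(-t)\Phi(t)\big)\big\|\le C\Lambda\sqrt\rho\,\|\Phi\|_\infty .
\end{equation}

\begin{lem}\label{lem:kick}
For $j<n\le n_0$ and $\tau\ge0$,
\[
\|w_nU_\Sigma(\tau)\T_j\Phi_{n-1}\|_{L^2_t}\le C\Lambda^{3/2}\rho^{-1/4}\|\Phi\|_\infty .
\]
\end{lem}

\begin{proof}
Write $R:=w_nU_\Sigma(\tau)\T_j$. For fixed variables $(q,k)$ of particle $j$,
\[
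(RU(t)F)(q,k)=e^{-iq\cdot X}\,w_nU(t)\,u_{q,k}\,b(q,k,P)F ,
\]
where $u_{q,k}$ is a function of the momenta and labels with modulus at most one. Apply \eqref{stri} and integrate over $(q,k)$. We get
\[
\int_\R\|RU(t)F\|^2dt\le C\|\T F\|^2\le C\|F\|^2 .
\]
Now consider a time interval of length $\rho^{-1/2}$. By \eqref{slow}, $\Phi_{n-1}$ is there a free solution plus a Duhamel integral, whose source has $L^1$ norm at most $C\Lambda\|\Phi\|_\infty$. By Minkowski's inequality, the $L^2$ norm of $R\Phi_{n-1}$ on that interval is at most $C\Lambda\|\Phi\|_\infty$. At most $C\Lambda\rho^{-1/2}$ such intervals cover $[0,t_*]$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:xi}}

By homogeneity we may assume $\|\Phi\|_\infty=1$. Duhamel's formula gives
\begin{equation}\label{duh}
\sqrt n\,w_n\Phi_n(t)=-i\sqrt\rho\sum_{j=1}^n\int_0^tw_nU_\Sigma(\tau)\T_j\Phi_{n-1}(t-\tau)\,d\tau .
\end{equation}
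Since $\T_j=w_j[v\theta]_j$, Lemma \ref{lem:disp} applies to every term.

For fixed $P$ and $k$, the operator $U(\tau)\T U(-\tau)$ is obtained by applying
\[
\exp\Big(-i\tau\,\frac{(-i\nabla_y+\kappa)^2-\kappa^2}{2\mu}\Big)
\]
to $V\theta_\kappa$. So \eqref{LS} is the identity
\begin{equation}\label{LSop}
-i\int_0^\infty w_nU(\tau)\T_nU(-\tau)\,d\tau=[w(\theta-1)]_n ,
\end{equation}
in which the integral converges absolutely by \eqref{disp}.

Let $\tau_0:=\rho^{-1/6}$. Note that a pointwise bound $\sqrt\rho\,A$ gives the bound $\Lambda^{1/2}A$ in $L^2_t$. We distinguish four contributions to $\|\xi_n\|_{L^2_t}$.

\emph{Times $t\le\tau_0$.} By \eqref{disp}, $\|\xi_n(t)\|\le Cn_0\Lambda^4\sqrt\rho$. These times contribute at most $C\Lambda^6(\rho\tau_0)^{1/2}$. From now on $t>\tau_0$.

\emph{The range $\tau>\tau_0$.} By \eqref{disp}, this part of \eqref{duh} and \eqref{LSop} contributes at most
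\[
C\Lambda^{1/2}n_0\Lambda^4\tau_0^{-1/2}\le C\Lambda^7\rho^{1/12}.
\]

\emph{The range $\tau\le\tau_0$ with $j=n$.} Replace $U_\Sigma(\tau)$ by $U(\tau)$, and $\Phi_{n-1}(t-\tau)$ by $U(-\tau)\Phi_{n-1}(t)$. By \eqref{slow}, the integrand changes by at most $C\Lambda\sqrt\rho\,\tau$. This contributes at most $C\Lambda^{3/2}\sqrt\rho\,\tau_0^2=C\Lambda^{3/2}\rho^{1/6}$. What remains cancels in $\xi_n$ against the corresponding part of \eqref{LSop}.

\emph{The range $\tau\le\tau_0$ with $j<n$.} By Lemma \ref{lem:kick}, these terms contribute at most
\[
Cn_0\sqrt\rho\,\tau_0\,\Lambda^{3/2}\rho^{-1/4}\le C\Lambda^{7/2}\rho^{1/12}.
\]

Adding the four bounds proves the proposition. \qed

\section{Difference between $\U(t)$ Dynamics and $\V(t)$ Dynamics}

Estimating the series \eqref{UV} term by term on all of $[0,t_*]$ would lose factorials of the number of collisions. We therefore compare $\U$ and $\V$ only on short intervals, and join the intervals using the isometry of $\V$. This requires $\Phi$ to stay close to the range of $Q$.

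\subsection{Estimates on short intervals}

For a path $F$ on $[0,\lambda]$, write $\tilde F(s):=U(-s)F(s)$ and
\[
\|F\|_*:=\sup_s\|F(s)\|+\sup_{s\ne s'}\frac{\|\tilde F(s)-\tilde F(s')\|}{(|s-s'|/\lambda)^{1/2}}.
\]

\begin{lem}\label{lem:step}
There is $C_0\ge1$ such that, for $1\le\lambda\le1/\rho$,
\[
\|\I F\|_*+\|\I^\circ F\|_*\le C_0\sqrt{\rho\lambda}\,\sup_s\|F(s)\|,\qquad\sup_s\|(\I-\I^\circ)F(s)\|\le C_0\sqrt{\rho\lambda}\;\lambda^{-1/4}\|F\|_* .
\]
\end{lem}

\begin{proof}
Define $\J$ and $\J^\circ$ like $\I$ and $\I^\circ$, with $U$ in place of $U_\Sigma$. Then
\[
\I F(t)=\J F(t)-i\rho\int_0^tU(t-s)\,\Sigma(P)\,\I F(s)\,ds ,
\]
and the same holds for $\I^\circ$ and $\J^\circ$. Since $\rho\lambda\le1$, Gronwall's lemma reduces the claims to $\J$ and $\J^\circ$.

Commuting $e^{-iq\cdot X}$ through the free evolution gives
\[
\big(U(-t)\J F(t)\big)(z,\omega)=-i\sqrt\rho\,e^{-iq\cdot X}B(z,\omega,P)\int_0^te^{is(\omega-\omega_0(q,P))}\tilde F(s)\,ds .
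\]
Take the norm in the momentum representation of the tracer, and substitute $\nu=\omega-\omega_0$. By \eqref{B1} and Plancherel's theorem in $\nu$, the increment between times $t'<t$ has squared norm at most $C\rho\int_{t'}^t\|F\|^2ds$. The same holds for $\J^\circ$. This proves the first bound.

Similarly, \eqref{B2} gives
\[
\|(\J-\J^\circ)F(t)\|^2\le C\rho\int\min(1,|\nu|)\,\Big\|\int_0^te^{is\nu}\tilde F(s)\,ds\Big\|^2d\nu .
\]
With $d:=\sqrt\lambda$ we have
\[
\min(1,|\nu|)\le\frac1d+\frac Cd\int_0^d|1-e^{i\tau\nu}|^2d\tau .
\]
Extend $\tilde F$ by zero outside $[0,t]$. Then $\int\|\tilde F(s+\tau)-\tilde F(s)\|^2ds\le3\tau\|F\|_*^2$. By Plancherel's theorem,
\[
\|(\J-\J^\circ)F(t)\|^2\le C\rho\,(\lambda/d+d)\|F\|_*^2\le C\rho\sqrt\lambda\,\|F\|_*^2 .\qedhere
\]
\end{proof}

We now fix $\lambda$ by $C_0\sqrt{\rho\lambda n_0}=1/2$. Note that $\|U_\Sigma(\cdot)F\|_*\le C\|F\|$. By Lemma \ref{lem:step} and a telescoping sum, for $t\le\lambda$,
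\[
\|I_l(t)\|\le(C_0\sqrt{\rho\lambda})^l,\qquad\|I_l(t)-I_l^\circ(t)\|\le Cl\,(C_0\sqrt{\rho\lambda})^l\lambda^{-1/4}.
\]
On the sectors kept by $E$, the square roots in \eqref{UV} are at most $n_0^{l/2}$. Summing over $l$ gives
\begin{equation}\label{window}
\|E\U(t)\|\le2,\qquad\|E(\U(t)-\V(t))Q\|\le C\lambda^{-1/4}\le C\Lambda^{1/2}\rho^{1/4}\qquad(t\le\lambda).
\end{equation}

\subsection{Estimate on negative ages}

\begin{lem}\label{lem:future}
For $t\le t_*$, we have $\|(1-Q)\Phi(t)\|\le C\Lambda^6\rho^{1/24}\|\Phi\|_\infty$.
\end{lem}

\begin{proof}
Assume $\|\Phi\|_\infty=1$ and fix $t$. For $0\le s\le t$, let $\Pi_s:=1(\alpha<s-t)$ and $\N_s:=d\Gamma(\Pi_s)$. Then $U(-s)\N_sU(s)$ does not depend on $s$, and $1-Q\le\N_t$. The operator $\N_s$ commutes with operators on the tracer, and $[\N_s,a^\dag(\T)]=a^\dag(\Pi_s\T)$. Hence
\begin{align}
\frac d{ds}\langle\Phi,\N_s\Phi\rangle&=2\rho\sum_{n=0}^{n_0}\langle\Phi_n,(\im\Sigma)\,\N_s\Phi_n\rangle+2\sqrt\rho\sum_{n=1}^{n_0}\im\big\langle\sqrt n\,w_n\Phi_n,[v\theta]_n\N_s\Phi_{n-1}\big\rangle\label{dN}\\
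&\quad+2\sqrt\rho\,\im\langle\Phi,a^\dag(\Pi_s\T)\Phi\rangle .\nonumber
\end{align}
Insert \eqref{xi} in the second sum. By \eqref{calculus},
\[
[w(\theta-1)]^\dag[v\theta]=\iint g(k)V(y)|\theta_\kappa(y)|^2\,dy\,dk-\Sigma(P),
\]
whose imaginary part is $-\im\Sigma$. So the terms without $\xi_n$ cancel the first sum in \eqref{dN}, except for its summand $n=n_0$, which is nonpositive. Using \eqref{age} for the last term, we obtain
\[
\frac d{ds}\langle\Phi,\N_s\Phi\rangle\le C\sqrt\rho\,n_0\sum_{n=1}^{n_0}\|\xi_n(s)\|+\frac{C\sqrt{\rho n_0}}{1+t-s}.
\]
The expectation vanishes at $s=0$. Integrating and using Proposition \ref{prop:xi} gives $\langle\Phi(t),\N_t\Phi(t)\rangle\le C\Lambda^{12}\rho^{1/12}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}

Divide $[0,t]$ into at most $C\Lambda^3$ intervals of a common length $\lambda'\le\lambda$. Neither $\U$ nor $\V$ lowers $\N$, and $Q\Theta=\Theta$. Hence
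\begin{align*}
(\Phi-E\Theta)(s+\lambda')&=E\V(\lambda')Q\,(\Phi-E\Theta)(s)\\
&\quad+E\big(\U(\lambda')-\V(\lambda')\big)Q\Phi(s)+E\U(\lambda')(1-Q)\Phi(s).
\end{align*}
The operator $E\V(\lambda')Q$ is a contraction. The last two terms are bounded by \eqref{window} and Lemma \ref{lem:future}. Adding over the intervals gives
\[
\|\Phi(t)-E\Theta(t)\|\le C\Lambda^9\rho^{1/24}\|\Phi\|_\infty .
\]
Since $\Lambda^9\rho^{1/24}\to0$ and $\|\Theta\|=1$, it follows that $\|\Phi\|_\infty\le2$. Finally, Proposition \ref{prop:theta} gives
\[
\|1(\N\ge n_0)\Theta(t)\|^2\le\sum_{n\ge n_0}\frac{(C\Lambda)^n}{n!}\le C\rho .
\]
The proposition follows. \qed

\section{Proof of Main Theorems}

\subsection{The error in the equation}

Define an operator $Z$ from the Fock space to $\bigoplus_{n\ge1}\HH_n$ by
\[
(ZF)_n:=\sqrt n\,w_nF_n+\sqrt\rho\,[w]_nF_{n-1}.
\]
Expanding the product shows that $H-H_0=Z^\dag(V/w^2)Z$, where $V/w^2$ acts on the last particle in each sector. By \eqref{xi},
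\begin{equation}\label{ZPhi}
(Z\Phi)_n=\xi_n+\sqrt\rho\,[w\theta]_n\Phi_{n-1}\quad(n\le n_0),\qquad(Z\Phi)_{n_0+1}=\sqrt\rho\,[w]_{n_0+1}\Phi_{n_0}.
\end{equation}
Let $\eta_n:=(V/w^2)_n\xi_n$ for $1\le n\le n_0$. Let $\eta_{n_0+1}:=\sqrt\rho\,[v]_{n_0+1}\Phi_{n_0}$, and let $\eta_n:=0$ otherwise. Using $w_1[v\theta]=\T$ and $[w]^\dag[v\theta]=\Sigma$, we find
\[
(H-H_0)\Phi=Z^\dag\eta+\sqrt\rho\,Ea^\dag(\T)\Phi+\rho\Sigma\,(\Phi-\Phi_{n_0}).
\]
Comparison with \eqref{Phi} gives
\begin{equation}\label{res}
H\Phi-i\partial_t\Phi=Z^\dag\eta-\rho\Sigma\,\Phi_{n_0}.
\end{equation}
This identity and the derivatives below are understood after conjugation by $U(t)$. In that picture each sector is continuously differentiable in time.

Since $\rho=\Lambda^{-500}$, Propositions \ref{prop:xi} and \ref{prop:compare} yield
\begin{gather}
\|\eta\|_{L^2_t}\le C\Lambda^8\rho^{1/12}+C\Lambda^{19/2}\rho^{1/24}\le C\Lambda^{-11},\label{eta}\\
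\int_0^{t_*}\rho\,\|\Sigma\Phi_{n_0}\|\,dt+\sup_{t\le t_*}\|\Phi(t)-\Theta(t)\|\le C\Lambda^{-10}.\label{rest}
\end{gather}

\subsection{Proof of Theorem \ref{thm:main}}

Let $p_\Lambda:=1(|P|\le\Lambda)$. Then
\[
\Tr|\gamma_0-p_\Lambda\gamma_0p_\Lambda|\le2\Lambda^{-1}(\Tr P^2\gamma_0)^{1/2}.
\]
Both evolutions are linear and contract the trace norm. It therefore suffices to treat a pure state $\psi=p_\Lambda\psi$.

By Proposition \ref{prop:apriori}, $\|(Z\Psi)_n\|_{L^2_t}\le C\Lambda^{15/2}$ for $n\le n_0+1$. By \eqref{res},
\[
\frac d{dt}\langle\Psi,\Phi\rangle=i\langle Z\Psi,\eta\rangle-i\rho\langle\Psi,\Sigma\Phi_{n_0}\rangle .
\]
So \eqref{eta} and \eqref{rest} give
\[
|\langle\Psi(t),\Phi(t)\rangle-1|\le C(n_0+1)^{1/2}\Lambda^{15/2}\Lambda^{-11}+C\Lambda^{-10}\le C\Lambda^{-5/2}.
\]
By \eqref{rest}, the same bound holds with $\Theta$ in place of $\Phi$. Both $\Psi$ and $\Theta$ are normalized, so $\|\Psi(t)-\Theta(t)\|\le C\Lambda^{-1}$. Taking partial traces and using Proposition \ref{prop:theta} proves the theorem. \qed

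\subsection{Proof of Theorem \ref{thm:diff}}

By Theorem \ref{thm:main} we may replace $\gamma_t$ by $\gamma^B_t$. For $p\in\R^3$, define from the momentum kernel
\[
\phi^p_t(P):=\gamma_t^B(P-p/2,P+p/2).
\]
Then $\|\phi^p_t\|_{L^1}\le1$ and $\int\phi^p_t\,dP=\Tr(e^{ip\cdot X}\gamma_t^B)$. Equation \eqref{QLBE} gives
\[
\partial_t\phi^p_t=\frac{i\,p\cdot P}{M}\,\phi_t^p+\rho\,\mathcal C_p\phi_t^p ,
\]
where
\begin{align*}
(\mathcal C_p\phi)(P)&:=-i\big(\Sigma(P-p/2)-\overline{\Sigma(P+p/2)}\big)\phi(P)\\
&\quad+\int\ell(z,P+q-p/2)\,\overline{\ell(z,P+q+p/2)}\,\phi(P+q)\,dz .
\end{align*}
The operator $\mathcal C_0$ is the forward generator of the process $P_s$. By Lemma \ref{lem:scat} and \eqref{B3}, $\|\mathcal C_p-\mathcal C_0\|_{L^1\to L^1}\le C|p|^{1/2}$ for $|p|\le1$.

Take $p=\varepsilon\rho\zeta$, with $\zeta$ fixed. Then $\rho t|p|^{1/2}\to0$, and $\phi_0^p\to\phi_0^0$ in $L^1$. The Duhamel and Feynman--Kac formulas give
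\begin{equation}\label{FK}
\Tr\big(e^{i\varepsilon\rho\zeta\cdot X}\gamma_t^B\big)=\mathbb E_{\phi_0^0}\exp\Big(\frac{i\varepsilon}{M}\,\zeta\cdot\int_0^{T/\varepsilon^2}P_s\,ds\Big)+o(1).
\end{equation}

We use the theorem of Kipnis and Varadhan \cite{KV} in the following form. Let $P_s$ be a stationary, reversible and ergodic Markov process with law $\pi$ and Dirichlet form $\E$. Let $u\in L^2(\pi)$ satisfy $|\int uF\,\pi|\le C\E(F)^{1/2}$ for all $F$. Then $S^{-1/2}\int_0^Su(P_s)ds$ converges in law, as $S\to\infty$, to a centered Gaussian. Its variance is $2\int_0^\infty\mathbb E_\pi[u(P_s)u(P_0)]ds$, which is finite.

Lemma \ref{lem:poincare} verifies these hypotheses for $u=\zeta\cdot P/M$. By rotation invariance the variance is $2D\zeta^2$, so $D<\infty$. The generator is bounded and self-adjoint on $L^2(\pi)$, so $D>0$ by the spectral theorem. Thus the expectation in \eqref{FK} would converge to $e^{-DT\zeta^2}$ if the initial law were $\pi$.

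Reversibility and ergodicity imply that $e^{s\mathcal C_0}\phi_0^0\to\pi$ in $L^1$ as $s\to\infty$. This proves the statement about the momentum. Also, for fixed $s_0$, removing $[0,s_0]$ from the integral in \eqref{FK} changes the expectation by $o(1)$. Taking $s_0$ large therefore allows us to replace the initial law by $\pi$. Hence \eqref{FK} converges to $e^{-DT\zeta^2}$, and L\'evy's continuity theorem completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:gen}}

We use analyticity in the coupling constant, as in spectral averaging. It suffices to treat a pure state $\psi$. The potential $V+uw^2$ gives the generator $H+uZ^\dag Z$.

For $\im u\le0$, the Dyson series of Section \ref{sec:poisson} defines the corresponding solution $\Psi^u(t)$. It is holomorphic in the open lower half-plane and continuous up to the real axis. Since $\frac d{dt}\|\Psi^u\|^2=2(\im u)\|Z\Psi^u\|^2$, its norm is at most one.

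Take $u=-iu_0=-i\Lambda^{-11}$ and $Y:=\Psi^u-\Phi$. By \eqref{res},
\begin{align*}
\frac d{dt}\|Y\|^2&\le-2u_0\|ZY\|^2+2\|ZY\|\,\|\eta-iu_0Z\Phi\|+C\rho\|\Sigma\Phi_{n_0}\|\\
&\le\frac{\|\eta-iu_0Z\Phi\|^2}{2u_0}+C\rho\|\Sigma\Phi_{n_0}\| .
\end{align*}
By \eqref{ZPhi}, $\|Z\Phi\|_{L^2_t}\le C\Lambda^{1/2}$. So \eqref{eta} and \eqref{rest} give $\|\Psi^{-iu_0}(t)-\Theta(t)\|\le C\Lambda^{-5}$.

Apply Poisson's formula to the bounded harmonic function $2-2\re\langle\Theta(t),\Psi^u(t)\rangle$. For real $u$ this function equals $\|\Psi^u(t)-\Theta(t)\|^2$. Hence
\[
\int_\R\frac{u_0}{u^2+u_0^2}\,\|\Psi^u(t)-\Theta(t)\|^2\,du\le C\Lambda^{-5}.
\]
Restrict to $|u|\le u_0$, use the Cauchy--Schwarz inequality, and take partial traces. \qed

\section{Expectation of the Interaction with respect to the Full Evolution}

This section proves Proposition \ref{prop:apriori}, under its hypotheses. On $\HH_n$ put $x_0:=X$, $p_0:=P$ and $m_0:=M$. For $j\ge1$ put $p_j:=-i\nabla_{x_j}+k_j$ and $m_j:=1$. Then
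\[
H_0=\K-\frac12\sum_{j=1}^nk_j^2,\qquad\K:=\sum_{j=0}^n\frac{p_j^2}{2m_j}.
\]

\begin{lem}\label{lem:kin}
For $t\le t_*$ and all $n$, we have $\|(\K+1)^{1/2}\Psi_n(t)\|\le C\Lambda\sqrt{n+1}$.
\end{lem}

\begin{proof}
The operator $\sum_jk_j^2$ commutes with $H_0+d\Gamma(V)$, and $g$ decays rapidly. So the Dyson series also converges with the weight $1+\sum_jk_j^2$. Since $\psi\in D(H)$, it follows that $\Psi_n$ is continuous in time with values in $D(\K)$, and $C^1$ with values in $\HH_n$.

Let $e(k):=k^2\,1(|k|>\Lambda)$ and $y(t):=\langle\Psi,\sum_je(k_j)\Psi\rangle$. From \eqref{H},
\[
|y'|\le2\sqrt\rho\,\|V\|_{L^2}\Big(\int eg\Big)^{1/2}y^{1/2}.
\]
Hence $y(t)\le C\rho t_*^2\int eg\le C$, because $g$ is a Schwartz function and $\Lambda$ is a power of $1/\rho$. Therefore $\langle\Psi_n,\sum_jk_j^2\Psi_n\rangle\le n\Lambda^2+C$.

Also $\|H\Psi(t)\|=\|H\psi\|\le C\Lambda^2$. Pair the $n$-th component of $H\Psi$ with $\Psi_n$. This gives $\langle\Psi_n,H_0\Psi_n\rangle\le C\Lambda^2+C(n+1)$, and the lemma follows.
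\end{proof}

Define the convex function $A$ and the symmetric operator $\D$ by
\[
A:=\sum_{0\le i<j\le n}m_im_j\langle x_i-x_j\rangle,\qquad\D:=i[\K,A]=\sum_{j=0}^n\frac{p_j\cdot\nabla_jA+\nabla_jA\cdot p_j}{2m_j}.
\]
Both are invariant under permutations of the gas particles. The pairs of gas particles are included in $A$, although they do not interact. They are what gives the recoil terms a sign.

\begin{lem}\label{lem:comm}
As forms on $\HH_n$, we have $i[H_0+d\Gamma(V),\D]\ge c\sum_{j=1}^nw_j^2$.
\end{lem}

\begin{proof}
The labels $k_j$ commute with $\D$. With $\Delta_m:=\sum_j\Delta_j/m_j$,
\[
i[\K,\D]=\sum_{i,j}\frac{p_i\cdot(\nabla_i\nabla_jA)\,p_j}{m_im_j}-\frac14\Delta_m^2A .
\]
The first term is nonnegative because $A$ is convex. Since $\Delta^2\langle y\rangle=-15\langle y\rangle^{-7}$ in $\R^3$, the second term is at least $c\sum_jw_j^2$.

Let $\mathbf n(y):=y/\langle y\rangle$. For each $l\ge1$,
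\[
i[V_l,\D]=-\nabla V(x_l-x_0)\cdot\sum_{j=0}^nm_j\big(\mathbf n(x_l-x_j)-\mathbf n(x_0-x_j)\big).
\]
The vector $-\nabla V(x_l-x_0)$ is a nonnegative multiple of $x_l-x_0$. The field $\mathbf n$ is the gradient of a convex function, so it is monotone. Hence every summand is nonnegative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Put $S_n:=\|\sqrt n\,w_n\Psi_n\|_{L^2_t}$. We have $|\nabla_jA|\le C(n+1)$ and $|\Delta_mA|\le C(n+1)^2$. So Lemma \ref{lem:kin} gives
\begin{equation}\label{Dbound}
\|\D\Psi_n\|+\big\|w_n^{-1}\D\,[V]_n\Psi_{n-1}\big\|\le C\Lambda(n+1)^{5/2}.
\end{equation}
For the second term we used that $[V]_n\Psi_{n-1}=V(x_n-X)\sqrt{g(k_n)}\,\Psi_{n-1}$, that $(|V|+|\nabla V|)/w\in L^2$, and that $\int k^2g<\infty$.

By Lemma \ref{lem:comm},
\[
\frac d{dt}\langle\Psi_n,\D\Psi_n\rangle\ge c\,n\|w_n\Psi_n\|^2-2\sqrt\rho\,\big|\big\langle\D\Psi_n,\;a^\dag([V])\Psi_{n-1}+a([V])\Psi_{n+1}\big\rangle\big| .
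\]
The creation term equals $\langle\sqrt n\,w_n\Psi_n,\,w_n^{-1}\D[V]_n\Psi_{n-1}\rangle$. For the annihilation term we use
\[
\|a([V])\Psi_{n+1}\|\le C\sqrt{n+1}\,\|w_{n+1}\Psi_{n+1}\| .
\]
Integrate over $[0,t_*]$, and use \eqref{Dbound} and $\sqrt{\rho t_*}=\Lambda^{1/2}$. We obtain
\[
S_n^2\le C\Lambda(n+1)^{5/2}\big(1+\Lambda^{1/2}(S_n+S_{n+1})\big).
\]
The number $S:=\sup_nS_n/(n+1)^3$ is finite, because $S_n^2\le nt_*$. The last inequality gives $S^2\le C\Lambda(1+\Lambda^{1/2}S)$. Hence $S\le C\Lambda^{3/2}$.
\end{proof}

\section{Ergodicity of the Collision Process}

We do not need a spectral gap for the collision operator. The following weaker inequality is enough. Let
\[
\E(F):=\frac12\iint\pi(P)\,r(P,P')\,|F(P)-F(P')|^2\,dP\,dP' .
\]

\begin{lem}\label{lem:poincare}
Let $g$ be the Maxwellian. Let $V$ be regular and radial, with $\int V\ne0$. Then the process $P_s$ is reversible with respect to $\pi$. For every $F\in L^2(\pi)$ there is a constant $F_0$ such that
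\begin{equation}\label{poinc}
\int\langle P\rangle\,|F(P)-F_0|\,\pi(P)\,dP\le C\,\E(F)^{1/2}.
\end{equation}
In particular, the process is ergodic, and $|\int PF\,\pi\,dP|\le C\E(F)^{1/2}$.
\end{lem}

\begin{proof}
Let $q=P-P'$. In \eqref{ell}, the component of $k$ along $q$ is
\[
k_\parallel=\frac{P^2-P'^2}{2M|q|}-\frac{|q|}2 .
\]
Moreover $\kappa=\kappa_\perp-q/2$, where $\kappa_\perp=\mu(k_\perp-P_\perp/M)$. Thus $r(P,P')$ is a constant times
\[
\frac{e^{-\beta k_\parallel^2/2}}{|q|}\int_{q^\perp}e^{-\beta k_\perp^2/2}\,|f(\kappa_\perp+q/2,\kappa_\perp-q/2)|^2\,dk_\perp .
\]
The integral is symmetric in $P$ and $P'$, because $P_\perp=P'_\perp$ and $V$ is invariant under reflections. The product $\pi(P)e^{-\beta k_\parallel^2/2}$ is also symmetric. This proves reversibility.

By Lemma \ref{lem:scat}(a), $f(\kappa+q,\kappa)\to-\frac\mu{2\pi}\int e^{-iq\cdot y}V\,dy$ as $|\kappa|\to\infty$, uniformly in $q$. So there are $d\in(0,1)$ and $\kappa_1$ such that $|f(\kappa+q,\kappa)|\ge c$ whenever $|q|\le2d$ and $|\kappa|\ge\kappa_1$. The excluded values of $k_\perp$ lie in a disc of fixed radius, whose complement has Gaussian measure bounded below. Hence
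\begin{equation}\label{lower}
r(P,P')\ge c\qquad\text{if }\ d/2\le|P-P'|\le2d\ \text{ and }\ |P^2-P'^2|\le3 .
\end{equation}

Given $P$, we construct a chain $P=P_{(0)},\dots,P_{(N)}=0$ with steps of length $d$. As long as $|P_{(j)}|\ge d$, choose $P_{(j+1)}$ orthogonal to $P_{(j)}-P_{(j+1)}$. This lowers the squared length by $d^2$. Once $|P_{(j)}|<d$, reach $0$ in two further steps. Thus
\[
N\le C\langle P\rangle^2,\qquad|P_{(j)}^2-P_{(j+1)}^2|\le d^2,\qquad P_{(j)}^2\le P^2+1 .
\]

Let $\mathcal B(P)$ be the ball with center $P$ and radius $d/(4\langle P\rangle)$. By \eqref{lower}, we have $\pi(x)r(x,x')\ge c\,\pi(P)$ for $x\in\mathcal B(P_{(j)})$ and $x'\in\mathcal B(P_{(j+1)})$. By the Cauchy--Schwarz inequality, the mean of $|F(x)-F(x')|$ over this product of balls is at most $C\langle P\rangle^3\pi(P)^{-1/2}\E(F)^{1/2}$. Let $F_0$ be the mean of $F$ over $\mathcal B(0)$. Summing along the chain gives
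\[
\frac1{|\mathcal B(P)|}\int_{\mathcal B(P)}|F-F_0|\le C\langle P\rangle^5\,\pi(P)^{-1/2}\,\E(F)^{1/2}.
\]
Multiply by $\langle P\rangle\pi(P)$ and integrate over $P$. The right side is integrable. The functions $\langle\cdot\rangle$ and $\pi$ vary by bounded factors on each ball, so by Fubini's theorem the left side dominates a multiple of the left side of \eqref{poinc}. This proves \eqref{poinc}. The last assertions follow, since $\E(F)=0$ forces $F$ to be constant and $\int P\,\pi\,dP=0$.
\end{proof}

\end{document}
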